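# Padé approximants to solutions of Fuchsian equations: a logarithmic Roth theorem and unboundedly many spurious poles.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a non-rational quotient of solutions of Fuchsian differential equations, with arbitrary singular points and arbitrary complex exponents. We show that a rational function with denominator of degree $n$ matches $f$ at infinity to order at most $2n+O(\log n)$, and that the $n$th diagonal Padé approximant has $O(\log n)$ poles on any compact subset of Stahl's domain. The number of these poles need not be bounded. For instance, with $s=\sin\log\frac{1+x}{4(1-x)}$ and $\kappa$ in a residual subset of $(-1,1)$, the polynomials orthogonal with respect to $s(1+\kappa s)(1-x^2)^{-1/2}$ have unboundedly many zeros in every disc outside $[-1,1]$.

## 1. Introduction: order of contact and spurious poles of Padé approximants.

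Let $f$ be meromorphic at infinity and not rational. Its $n$th diagonal Padé approximant $p_n/q_n$ is defined by
$$q_n\ne0,\qquad \deg q_n\le n,\qquad R_n=q_nf-p_n=O(z^{-n-1}).\tag{1}$$
When $f$ is the Cauchy transform of a weight, $q_n$ is an orthogonal polynomial for that weight. If the weight is not positive, two irregularities can occur.

The first is an excess of contact. Write $\operatorname{ord}$ for the order of vanishing at infinity. If $p/q$ is a convergent of the continued fraction of $f$, then
$$\operatorname{ord}(f-p/q)-2\deg q\tag{2}$$
is the degree of the next partial quotient. A large value means a long run of vanishing Hankel determinants.

The second is the presence of *spurious poles*: poles of $p_n/q_n$ that stay away from the cuts and poles of $f$.

The size of both has been much studied for solutions of differential equations.

1. Kolchin [Ko] asked whether Roth's theorem holds for such functions, that is, whether (2) is at most $\varepsilon\deg q+C_\varepsilon$. This was proved for algebraic functions by Uchiyama [U], and for solutions of linear equations by D. and G. Chudnovsky [Chu] and by Osgood [Os].

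2. For functions with finitely many branch points, Stahl [St3] proved convergence in capacity outside a compact set of minimal capacity. His theorem leaves room for $o(n)$ spurious poles.

3. For algebraic functions, both quantities have been conjectured to be bounded. The first conjecture, known as "$\varepsilon=0$", is due to Gonchar and the Chudnovskys, and the second to Nuttall and Stahl (see [N], [St4], [AY2]). Aptekarev and Yattselev [AY1], [AY2] proved them for algebro-logarithmic branch points under genericity assumptions.

4. Boundedness is also known in special classes. For (2), it follows from Laguerre's identities [Lag] for linear equations of the first order, whatever the exponents, and Zannier [Z] treats quadratic functions. For spurious poles, see [MRS] for products of powers, and [BKT] for weights on an interval whose argument has bounded variation.

We consider both questions for the whole class of Fuchsian equations, where the published bounds that I know are $o(n)$. Theorems 1 and 2 replace them by $O(\log n)$, with no assumption on the singular points, the exponents or the monodromy. Theorem 3 settles the boundedness of spurious poles in this class: it fails, already for an elementary function with two branch points.

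The statement "$\varepsilon=0$" is **not** proved here for Fuchsian equations. Section 6 shows that the logarithm in Theorem 1 cannot be removed under the analytic hypotheses that the proof uses.

The proofs borrow several devices. The idea that $q_n$ and $R_n$ continue each other across the cuts is Nuttall's [N]. The lenses come from the steepest descent method [DZ], and gluing by maxima comes from [Ri]. In Section 5, Kronecker's theorem is applied to the sign changes of a weight, as in Stahl's example [St2], and resolvents are estimated through fractional moments, as in [AM].

## 2. Tame functions and Fuchsian equations.

We first isolate the properties that will be used.

**Definition:** A function $f$, meromorphic at infinity, is *tame* if there are a nonempty compact set $S\subset\mathbb C$ with connected complement $D=\overline{\mathbb C}\setminus S$, and a finite set $V\subset S$ of *vertices*, with the following properties. Here $g$ is the Green function of $D$ with pole at infinity.

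**(a)** Near each $a\in S$ there are a conformal coordinate $\zeta$ with $\zeta(a)=0$ and an integer $d\ge1$ such that $g=|\operatorname{Im}\zeta^{d/2}|$, and $S$ consists of the $d$ rays where this vanishes. If $a\notin V$, then $d=2$.

**(b)** $f$ is single-valued and meromorphic in $D$. It continues meromorphically from both sides across each arc of $S\setminus V$, and the jump $\rho=f_+-f_-$ is not identically zero.

**(c)** At a vertex, put $\zeta=e^{-\tau+i\theta}$. The branches of $f$ in the $d$ sectors continue meromorphically to all large $\tau$ and all real $\theta$. Each of these branches and each jump, say $h$, has a *growth function*
$$\ell(\tau)=\alpha\tau+\beta\log\tau,\qquad \alpha,\beta\in\mathbb R,$$
in the following sense. For every $\Theta$, the number of zeros and poles of $h$ in $[\tau_1,\tau_1+1]\times[-\Theta,\Theta]$, and the integral of $\bigl|\log|h|-\ell\bigr|$ over this rectangle, stay bounded as $\tau_1\to\infty$.

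Apply (c) on a larger rectangle and use interior estimates for harmonic functions. With $\omega=\log\zeta$, we get on each rectangle
$$\log|h|-\ell=\sum_i\pm\log|\omega-\omega_i|+(\text{a function bounded in }C^2),\tag{3}$$
where the number of terms and the $C^2$ bound do not depend on $\tau_1$.

**Definition:** A non-rational function, meromorphic at infinity, is *Fuchsian* if it equals $y_1/y_2$, where $y_1$ and $y_2$ solve linear differential equations with rational coefficients and only regular singular points on the sphere.

**Proposition:** *Fuchsian functions are tame.*

Indeed, $f$ continues meromorphically along every path of $\mathbb C$ avoiding a finite set. For such a function, Stahl [St1], [St5] proved the following. There is a smallest compact set $S$ of minimal capacity in whose connected complement $f$ is single-valued and meromorphic. It is a finite union of points and analytic arcs. If it contains an arc, then $(2\partial_zg)^2$ is a rational function, and the arcs are trajectories of the corresponding quadratic differential.

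Near a singular point, $y_1$ and $y_2$ are finite sums
$$\sum\zeta^{\alpha}(\log\zeta)^kh_{\alpha,k}(\zeta),\qquad \alpha\in\mathbb C,\quad h_{\alpha,k}\text{ holomorphic}.\tag{4}$$
Suppose that $f$ is single-valued around such a point. Some polynomial in the local monodromy operator sends $y_2$ to a nonzero eigenfunction $\zeta^\alpha h_2$. It sends $y_1=fy_2$ to an eigenfunction $\zeta^\alpha h_1$. Here $h_1$ and $h_2$ are meromorphic at $0$, so $f=h_1/h_2$ is too.

Therefore $S$ has no isolated points, and it is not empty since $f$ is not rational. Property (a) is the normal form of the quadratic differential. We put in $V$ the singular points lying on $S$ and the points where $d\ne2$. If a jump vanished identically, part of its arc could be removed from $S$. This gives (b).

Branches and jumps are quotients of nonzero sums (4), so it suffices to check (c) for one such sum. Keep the terms with the least real part $a$ of the exponent, and among them those with the highest power $k$ of the logarithm. The sum becomes
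$$e^{a\omega}\omega^k\Bigl(\sum_l c_le^{i\gamma_l\omega}+o(1)\Bigr),$$
uniformly for bounded $\theta$, with distinct real $\gamma_l$ and $c_l\neq0$. A real translation of $\omega$ multiplies each $c_l$ by a number of modulus one. The translates of the exponential sum thus lie in a compact family of entire functions that does not contain $0$. This gives (c), with $\ell=-a\tau+k\log\tau$. ∎

When several $\gamma_l$ are present, the jump may have infinitely many zeros on $S$. This will be exploited in Section 5.

## 3. Continuation relations and an almost subharmonic function.

Let $f$ be tame, and let $p,q$ be polynomials with
$$q\ne0,\qquad\deg q\le n,\qquad R=qf-p=O(z^{-n}).\tag{5}$$
In this section and the next, constants do not depend on $n$, $p$ or $q$. Subscripts $\pm$ denote continuations across an arc from its two sides. We have
$$R_+-R_-=\rho q,\qquad g_++g_-=0.\tag{6}$$
These relations do not involve $n$. We use them to join $\log|R|+ng$ and $\log|q|-ng$ into one function on the sphere whose Laplacian has small total variation.

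*Lenses.* Surround each arc of $S\setminus V$ by simply connected open sets $L_1\subset L_2\subset L_3$, each containing the closure of the preceding one except for the endpoints. Near a vertex, $L_k$ is the sector of half-angle $k\pi/(4d)$ about the ray. Take the lenses thin enough that those of different arcs are disjoint, and that $f_\pm$ are meromorphic and $g_\pm$ harmonic near $\overline{L_3}\setminus V$.

Fix smooth functions $\chi$ and $\eta$ on $\mathbb C\setminus V$, depending only on $\theta$ near the vertices, such that:

- $\chi=1$ on each $L_2$, and $\chi$ is supported in the lenses $L_3$;
- $\eta=1$ near each $\overline{L_1}\setminus V$, and $\eta=-1$ near the complement of the lenses $L_2$.

*Weights.* At a vertex, let $\ell_j$ be the growth function of the jump on the ray $\theta=2\pi j/d$, so that $\ell_{j+d}=\ell_j$. In the sector between rays $j$ and $j+1$, put
$$\psi_j=A_j(\tau)+(-1)^jB(\tau)\theta,\qquad\text{where}\quad A_j+A_{j-1}=-\ell_j.$$
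Then $\psi_j+\psi_{j-1}+\ell_j=0$ identically. We also need $\psi_{j+d}(\tau,\theta+2\pi)=\psi_j(\tau,\theta)$. The recursion gives $A_d=(-1)^dA_0+\Lambda$, where $\Lambda$ is an alternating sum of the $\ell_j$. So we take

- $A_0=\Lambda/2$ and $B=0$ if $d$ is odd;
- $A_0=0$ and $B=-\Lambda/(2\pi)$ if $d$ is even.

For bounded $\theta$, the $\psi_j$ are $O(\tau)$ and their Laplacians in $(\tau,\theta)$ are bounded.

Multiply all the $\psi_j$ and $\ell_j$ by one smooth function of $\tau$, equal to $1$ near the vertex and to $0$ outside a small disc. Doing so at every vertex defines a smooth function $\psi$ in $D$, with smooth continuations $\psi_\pm$ to each $L_3$. It also defines a smooth function $\ell$ in each $L_3$, and there
$$\psi_++\psi_-+\ell=0.\tag{7}$$
Put $\sigma=\chi\,(\log|\rho|-\ell)$.

Let $\nu$ be the sum of the following positive measures:

- $|\Delta\psi|$ in $D$, and $|\Delta\psi_\pm|$ in the lenses $L_3$;
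- $|\Delta\sigma|$ and $|\Delta\eta|$;
- $2\pi$ times the counting measures of the finite poles of $f$ in $D$, and of the poles of $f_\pm$ in the lenses $L_3$.

The mass of a Laplacian is conformally invariant. By (c) and (3), $\nu$ therefore has bounded mass in each annulus $\tau_1\le\tau\le\tau_1+1$ about a vertex. Hence
$$\nu\bigl(\text{complement of the discs }|\zeta|<\delta\bigr)=O(\log(1/\delta)).\tag{8}$$

*Gluing along the arcs.* Define
$$\begin{aligned}
u&=\max\bigl(\log|R|+ng+\psi,\ \ \log|q|-ng-\psi+\sigma\bigr)&&\text{in }D,\\
\tilde u&=\max\bigl(\log|R_+|+ng_++\psi_+,\ \ \log|R_-|+ng_-+\psi_-\bigr)&&\text{in }L_2.
\end{aligned}\tag{9}$$
Remove from each vertex the disc $|\zeta|<\delta$, where
$$\delta^{d/2}=A\,\frac{\log n}{n}.$$
Near a vertex and outside $L_1$, we have $g\ge c|\zeta|^{d/2}$. So, if the constant $A$ is large enough and $n$ is large, then $2ng\ge|\psi_+-\psi_-|$ on what remains of $L_2\setminus L_1$.

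On the $+$ side of that region, (6) and (7) show that $e^u=\max(X,Y)$ and $e^{\tilde u}=\max(X,Y')$, where
$$X=|R_+|e^{ng+\psi_+},\qquad Y=|R_+-R_-|e^{-ng+\psi_-},\qquad Y'=|R_-|e^{-ng+\psi_-}.$$
Since $|Y-Y'|\le X$, we get $|u-\tilde u|\le\log2<1$. The $-$ side is symmetric. Outside the discs, set
$$U_1=\begin{cases}\tilde u+\eta&\text{in }L_1,\\ \max(u,\tilde u+\eta)&\text{in }L_2\setminus L_1,\\ u&\text{elsewhere.}\end{cases}\tag{10}$$
The formulas agree near their common boundaries. The inequality $\Delta(\cdot)\ge-\nu$ is preserved by maxima, as one sees by adding a local potential of $\nu$. Thus $\Delta U_1\ge-\nu$. By (5), $U_1$ is bounded above near infinity, so it extends there as a subharmonic function.

**Lemma 1.** *For large $n$, there is an integrable function $U$ on the sphere, equal to $U_1$ outside the discs $|\zeta|\le e^3\delta$, such that $\Delta U$ is a measure of total variation $O(\log n)$.*

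Indeed, at each vertex choose radii $r_1\in(\delta,e\delta)$ and $r_2\in(e^2\delta,e^3\delta)$. By (c), we can arrange that both circles stay at a fixed positive distance, in the coordinate $\omega$, from the zeros and poles of the branches and jumps.

Near these circles, (3) gives $|f|,|f_\pm|,|\rho|^{\pm1}\le n^C$. Also $ng$, $\psi$, $\psi_\pm$ and $\sigma$ are $O(\log n)$ there. The pairs $(R,q)$ and $(R_+,R_-)$ are obtained from $(p,q)$ by matrices which, with their inverses, are bounded by a power of $n$. So the subharmonic function $u_0=\log\max(|p|,|q|)$ satisfies
$$|U_1-u_0|<C_1\log n$$
near both circles.

Let $\eta_0$ be a fixed smooth function of $|\zeta|/\delta$, equal to $1$ for $|\zeta|\le e\delta$ and to $-1$ for $|\zeta|\ge e^2\delta$. Put
$$U=\begin{cases}u_0+C_1\log n&\text{for }|\zeta|\le r_1,\\ \max(U_1,\ u_0+C_1\eta_0\log n)&\text{for }r_1\le|\zeta|\le r_2,\end{cases}$$
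and $U=U_1$ elsewhere. Again the formulas agree near their common boundaries.

The term in $\eta_0$ adds $O(\log n)$ to the negative part of the Laplacian. With (8), the whole negative part of $\Delta U$ has mass $O(\log n)$. The total mass of $\Delta U$ on the sphere is zero, so the positive part obeys the same bound. ∎

## 4. Logarithmic bounds for the order of contact and for spurious poles.

**Theorem 1.** *Let $f$ be tame, for instance Fuchsian. There is a constant $C$ such that, for all polynomials $p$ and $q\neq0$,*
$$\operatorname{ord}(f-p/q)\le2\deg q+C\log(2+\deg q).$$

Indeed, let $m=\deg q$ and $\operatorname{ord}(f-p/q)=2m+e$, with $e\ge0$. Put $k=\lfloor e/2\rfloor$ and $n=m+k$. Then $\deg q=n-k$ and $R=O(z^{-n-k})$, so (5) holds.

Near infinity, $U=u\le-k\log|z|+O(1)$. Hence $\Delta U$ has an atom of mass at least $2\pi k$ at infinity. By Lemma 1, either $n$ is bounded or $k\le C\log(m+k)$. In both cases $k=O(\log(2+m))$. ∎

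In particular, a run of vanishing Hankel determinants of $f$ that starts at order $m$ has length $O(\log m)$.

**Theorem 2.** *Let $f$ be tame, for instance Fuchsian, and let $K\subset D$ be compact. Then $q_n$ and $R_n$ have $O(\log n)$ zeros in $K\setminus\{\infty\}$, and, with respect to spherical area,*
$$\int_K\Bigl|\,\log|f-p_n/q_n|+2ng\,\Bigr|=O(\log n).$$

Indeed, multiply $(p_n,q_n)$ by a constant so that $U$ has mean zero on the sphere. Then $U$ is the potential of its Laplacian, and Lemma 1 gives
$$\|U\|_{L^1}=O(\log n).\tag{11}$$

Put $v_1=\log|R_n|+ng$ and $v_2=\log|q_n|-ng$. These are subharmonic in $D$, apart from a fixed term in $v_1$ due to the poles of $f$. By (6), (9) and (10), on any compact subset of $D$ both are at most $U$ plus a fixed integrable function. By (11) and the sub-mean inequality, $v_1/\log n$ and $v_2/\log n$ are locally bounded above, again apart from that fixed term.

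A sequence of subharmonic functions on a domain that is locally bounded above is either bounded in $L^1_{\rm loc}$, or has a subsequence tending locally uniformly to $-\infty$ ([Hö], Theorem 4.1.9). We exclude the second alternative.

Take a small disc $\Omega\subset L_1$, centred on an arc and free of zeros and poles of $f_\pm$ and $\rho$. The functions
$$v_\pm=\log|R_{n,\pm}|+ng_\pm$$
are subharmonic in $\Omega$, and $U=\max(v_+,v_-)+O(1)$ there. So the same alternative applies to $v_\pm/\log n$ in $\Omega$.

- Suppose $v_1/\log n\to-\infty$. Each of $v_\pm$ equals $v_1$ on one half of $\Omega$, so both $v_\pm/\log n$ tend to $-\infty$ in $\Omega$.
- Suppose $v_2/\log n\to-\infty$. On the $+$ side, (6) gives $v_-\le\max(v_2,\,v_1-2ng)+O(1)$, and the same holds for $v_+$ on the $-$ side. Again both $v_\pm/\log n$ tend to $-\infty$ in $\Omega$.

Either case contradicts (11). So $v_1$ and $v_2$ are $O(\log n)$ in $L^1_{\rm loc}(D)$. Testing their Laplacians against a cutoff function bounds the numbers of zeros. The integrand in the statement is $|v_1-v_2|$. ∎

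The two examples that follow show what can and cannot be expected beyond these bounds.

## 5. Example 1. Unboundedly many spurious poles: $s(1+\kappa s)(1-x^2)^{-1/2}$ on $[-1,1]$.

Let
$$d\mu=\frac{dx}{\pi\sqrt{1-x^2}},\qquad s(x)=\sin\log\frac{1+x}{4(1-x)},\qquad f_\kappa(z)=\int_{-1}^1\frac{s(1+\kappa s)}{z-x}\,d\mu .$$
Comparing jumps on $(-1,1)$ gives the closed form
$$f_\kappa(z)=\frac1{\sqrt{z^2-1}}\left(\frac{\sin L}{\cosh\pi}+\frac\kappa2-\frac{\kappa\cos2L}{2\cosh2\pi}\right),\qquad L=\log\frac{z+1}{4(z-1)}.$$
This is a linear combination of the functions $(z+1)^{a-1/2}(z-1)^{-a-1/2}$ with $a=0,\pm i,\pm2i$. So $f_\kappa$ is Fuchsian, $S=[-1,1]$, and $f_\kappa$ is holomorphic in $D$.

**Theorem 3.** *There is a residual set of $\kappa\in(-1,1)$ with the following property. Given any finite family of open discs in $\mathbb C\setminus[-1,1]$, there are infinitely many $n$ for which the $n$th Padé approximant to $f_\kappa$ has a pole in every one of them. In particular, the number of poles in any one such disc is unbounded.*

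We shall construct a polynomial with prescribed zeros that is almost orthogonal for a given $\kappa_0$. We then show that the true orthogonal polynomial has nearly the same zeros for some $\kappa$ close to $\kappa_0$.

*Coordinates.* Put
$$z=\frac12\Bigl(w+\frac1w\Bigr)=\frac{t^2-1}{t^2+1},\qquad w=\frac{t+i}{t-i}.$$
Then $D$ corresponds to $|w|>1$ and to $\operatorname{Im}t>0$, with $z=\infty$ at $t=i$. Functions on $[-1,1]$ become even functions of real $t$, and $d\mu$ becomes $dt/(\pi(1+t^2))$ on $\mathbb R$. Call $F$ *symmetric* if $F(-\bar t)=\overline{F(t)}$. This means that its expansions in $w$ have real coefficients.

The zeros of $s$ are simple. They lie at $t=\pm t_k$, where
$$t_k=2\lambda^k,\qquad \lambda=e^{\pi/2},\qquad k\in\mathbb Z.$$
The numbers $w_k=(t_k+i)/(t_k-i)$ are multiplicatively independent. To see this, recall that $\lambda$ is transcendental (Gelfond), so a relation $\prod w_k^{m_k}=1$ is an identity in $\lambda$. For $k\ne0$, the zeros and poles of $w_k$ lie on the circle $|\lambda|=2^{-1/k}$. These circles are distinct, so $m_k=0$. Finally, $w_0=(3+4i)/5$ is not a root of unity.

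Fix $\kappa_0\in(-1,1)$ and put $s_0=s(1+\kappa_0s)$. Fix also distinct non-real points $z_1,\dots,z_K$, forming a set closed under conjugation.

**Lemma 2.** *There are a function $F_\infty$, holomorphic in $D$, nonzero at infinity and vanishing at the $z_j$, and a function $H_\infty$, holomorphic in $|w|<1$ and vanishing only at $0$, with the following property. Along some sequence of pairs $(\varepsilon,n)\to(0,\infty)$, there are real polynomials $v$ of degree at most $n$, and uniformly bounded symmetric holomorphic functions $H$ in $|w|<1$, vanishing at $w=0$, such that*
$$\|h/s_0-v\|_{L^2(\mu)}\le\varepsilon,\qquad\text{where } h=2\operatorname{Re}(w^nH)\text{ on }|w|=1,\tag{12}$$
*and such that $w^{-n}v\to F_\infty$ and $H\to H_\infty$ locally uniformly.*

Indeed, put
$$\pi_k=\pm\frac{t^2-t_k^2}{t^2+t_k^2},\qquad b_k=\pm\frac{t+it_k}{t-it_k},$$
with the sign $+$ for $k<0$ and $-$ for $k\ge0$. The product $\Pi=\prod_k\pi_k$ converges, and $\Pi(\lambda t)=-\Pi(t)$. On $t>0$, the function $s_0/\Pi$ is real analytic, has no zeros, and is invariant under $t\mapsto e^\pi t$. So
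$$\log|s_0/\Pi|=\sum_{j\in\mathbb Z}\gamma_j|t|^{2ij},$$
with exponentially decreasing coefficients. The Szegő function
$$G(t)=\exp\sum_j\frac{\gamma_j(-it)^{2ij}}{2\cosh\pi j}$$
is symmetric. It is holomorphic and bounded, together with $1/G$, in a sector slightly wider than the upper half-plane. On the real line, $s_0=\pm\Pi(t)G(t)G(-t)$.

Let $\xi_j$ be the $t$-coordinate of $z_j$. With the same sign, put
$$r(t)=\frac{t+i}{t-it_0}\prod_{j=1}^K\frac{t-\xi_j}{t-it_j},\qquad H_\infty=\pm r(t)G(-t),\qquad F_\infty=\frac{r(t)}{\Pi(t)G(t)}.$$
The poles of $r$ are cancelled in $F_\infty$ by zeros of $1/\Pi$, and no $t_k$ equals $1$. So $F_\infty$ and $H_\infty$ have the stated zeros. On the real line, $H_\infty=s_0F_\infty$.

For $M\ge K$, set
$$H=H_\infty\prod_{|k|>M}\pi_kb_k,\qquad F=\frac rG\cdot\frac{\prod_{|k|>M}b_k}{\prod_{|k|\le M}\pi_k}.$$
We still have $H=s_0F$ on the real line. Each $\pi_kb_k$ is holomorphic and bounded by $1$ in the lower half-plane. So the functions $H$ are uniformly bounded, and tend to $H_\infty$ as $M\to\infty$.

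The function $F$ has simple poles at $\pm t_k$ for $|k|\le M$, and at $it_k$ for $|k|>M$. Its residue at $it_k$ is $O(t_k)$, uniformly in $M$, because $|1/\pi_j|\le1$ on the imaginary axis and $\prod_{j\ne k}|b_j(it_k)|$ is bounded. The poles $it_k$ are therefore removed by subtracting a symmetric series
$$P=\sum_{k<-M}\frac{\beta_kt_k}{t-it_k}+\sum_{k>M}\frac{\beta_kt}{t-it_k},\qquad\beta_k=O(1).$$
Its $k$th term has norm $O(\lambda^{-|k|/2})$ in $L^2(\mu)$. Hence $\|P\|_{L^2(\mu)}=O(\lambda^{-M/2})$, and $F-P\to F_\infty$ locally uniformly in $D$ as $M\to\infty$. Removing the real poles too, we obtain
$$F=P+F_0+\sum_{|k|\le M}\Bigl(\frac{c_kw_k}{w-w_k}+\frac{\bar c_k\bar w_k}{w-\bar w_k}\Bigr),\qquad c_k\ne0.\tag{13}$$

Here $F_0$ belongs to the Hardy space $H^2$ of $|w|>1$. For if the product of the $b_k$ is truncated, the corresponding $F_0$ is bounded. As the truncation is removed, its boundary values converge in $L^2$: uniformly near the real poles, and elsewhere by dominated convergence and the bound on the terms of $P$.

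Now fix $M$. By Kronecker's theorem, there is a sequence $n\to\infty$ along which all the $c_kw_k^n$, $|k|\le M$, have real limits. Interpolation at the $w_k$ and $\bar w_k$ gives real polynomials $\varphi_n(w)\to1$, of fixed degree, such that all the $c_k\varphi_n(w_k)w_k^n$ are real.

Replace $H$ by $\varphi_nH$. On the unit circle, (13) then holds for $\varphi_nF$ with the same $F_0$, with $c_k\varphi_n(w_k)$ in place of $c_k$, and with $P$ changed by $o(1)$ in $L^2$. So we may assume that the $c_kw_k^n$ are real.

Let $\sum_{j\ge0}d_jw^{-j}$ be the expansion of the last two terms of (13). The $d_j$ are real and bounded. The part $j\ge n$ of the expansion of $F_0$ tends to $0$ in $L^2$. For a pole term,
$$w^n\frac{c_kw_k}{w-w_k}=c_k\sum_{j=1}^{n-1}w_k^jw^{n-j}+c_kw_k^n\,\frac{w}{w-w_k}.$$
The last term has constant real part on $|w|=1$, since $c_kw_k^n$ is real and $\operatorname{Re}\frac w{w-w_k}=\frac12$. Consequently
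$$v=\sum_{j<n}d_j(w^{n-j}+w^{j-n})+2\sum_{|k|\le M}c_kw_k^n$$
is a real polynomial in $z$ of degree at most $n$, and
$$\|h/s_0-v\|_{L^2(\mu)}=O(\lambda^{-M/2})+o(1).$$
Also $w^{-n}v\to F-P$ locally uniformly in $D$ as $n\to\infty$. Taking first $M$ and then $n$ large proves the lemma. ∎

We now prove Theorem 3.

*The orthogonal polynomial as a resolvent.* Give the polynomials of degree at most $n$ the scalar product $\langle a,b\rangle=\int a\bar b\,s^2d\mu$. Define a self-adjoint operator $J$ on them by
$$\langle Ja,b\rangle=\int a\bar b\,s\,d\mu.$$
Since $\log|s|\in L^1(\mu)$, there is an outer function in $|w|>1$ with boundary modulus $|s|$. Multiplying $w^{-n}a$ by it gives an $H^2$ function of norm $\|a\|$. So
$$|w^{-n}a(z)|\le C\|a\|\tag{14}$$
on compact subsets of $D$, uniformly in $n$.

Let $e$ represent the functional $a\mapsto(w^{-n}a)(\infty)$. By (14), $\|e\|\le C$. Put
$$q=(J+\kappa)^{-1}e,\qquad m(\kappa)=\langle q,e\rangle=(w^{-n}q)(\infty).$$
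Then $\int q\,a\,s(1+\kappa s)\,d\mu=0$ whenever $\deg a<n$. So $q$ is a Padé denominator of $f_\kappa$.

Suppose that $J+\kappa$ is invertible and $m(\kappa)\ne0$. Every Padé denominator is then a multiple of $q$, and so has degree exactly $n$. It follows that $q$ has no zero in common with its numerator. Its zeros are thus poles of the approximant, and they depend continuously on $\kappa$.

*Consequences of Lemma 2.* As $H$ vanishes at $w=0$, the function $h$ is orthogonal in $L^2(\mu)$ to all polynomials of degree at most $n$. So (12) gives
$$\|(J+\kappa_0)v\|\le2\varepsilon,\qquad\|v\|\le C,\qquad\langle v,e\rangle\to F_\infty(\infty)\ne0.\tag{15}$$

By Hurwitz's theorem, $v$ has zeros $z_j'\to z_j$. The polynomial $q$ is orthogonal to $v(x)/(z_j'-x)$ for the weight $s(1+\kappa s)\,d\mu$. In this relation, substitute
$$v\,s(1+\kappa s)=h+s(1+\kappa_0s)(v-h/s_0)+(\kappa-\kappa_0)s^2v.$$
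The first term is evaluated by
$$\int\frac{qh}{z-x}\,d\mu=q(z)\int\frac{h}{z-x}\,d\mu=\frac{2\,q(z)\,w^{-n}H(1/w)}{\sqrt{z^2-1}},$$
where $H$ is regarded as a function of $w$. Since $H_\infty(1/w)\ne0$ at $z_j$, we obtain
$$(w^{-n}q)(z_j')=\langle q,a_j\rangle+(\kappa-\kappa_0)\langle q,a_j'\rangle,\qquad\|a_j\|\le C\varepsilon,\quad\|a_j'\|\le C,\tag{16}$$
with vectors $a_j,a_j'$ that do not depend on $\kappa$.

*Choice of $\kappa$.* Let $\kappa$ be a real random variable distributed according to the Poisson kernel at $\kappa_0+i\varepsilon$. If $\phi$ is a rational function whose imaginary part has constant sign in the upper half-plane, then
$$\mathbb E|\phi(\kappa)|^{1/2}\le\sqrt2\,|\phi(\kappa_0+i\varepsilon)|^{1/2}.\tag{17}$$
This is Kolmogorov's inequality: for the right sign, $\operatorname{Re}(\pm i\phi)^{1/2}$ is a positive harmonic majorant of $|\phi|^{1/2}/\sqrt2$.

Apply (17) to diagonal matrix elements of $(J+\kappa)^{-1}$, and polarize. For every fixed vector $a$,
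$$\mathbb E|\langle q,a\rangle|^{1/2}\le C(\|a\|/\varepsilon)^{1/2}.\tag{18}$$
Next, (15) gives
$$|m(\kappa_0+i\varepsilon)|\ge\varepsilon\|(J+\kappa_0+i\varepsilon)^{-1}e\|^2\ge\frac{\varepsilon\,|\langle e,v\rangle|^2}{\|(J+\kappa_0-i\varepsilon)v\|^2}\ge\frac c\varepsilon.$$
So (17), applied to $1/m$, yields
$$\mathbb E|\varepsilon m(\kappa)|^{-1/2}\le C.\tag{19}$$

Fix a domain $\Omega=\{|w|>1+\delta_0\}$, with $\delta_0>0$, containing all the $z_j$. By (14), (18), (19) and Markov's inequality, there is a constant $A$, independent of $\varepsilon$, such that with positive probability
$$|\kappa-\kappa_0|\le A\varepsilon,\qquad|\varepsilon m(\kappa)|\ge\frac1A,\qquad\int_\Omega|\varepsilon w^{-n}q|^{1/2}\le A,$$
$$|\langle q,a_j\rangle|\le A,\qquad|\varepsilon\langle q,a_j'\rangle|\le A\qquad(j=1,\dots,K).$$
The integral is taken with respect to spherical area. For each $\varepsilon$, choose such a $\kappa$ with $J+\kappa$ invertible.

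The functions $\varepsilon w^{-n}q$ are then locally bounded in $\Omega$, by subharmonicity of the square root of their modulus. They have modulus at least $1/A$ at infinity. By (16), they are $O(\varepsilon)$ at the $z_j'$. A subsequence therefore converges to a function that is not identically zero and vanishes at every $z_j$. By Hurwitz's theorem, $q$ has zeros tending to every $z_j$, while $\kappa\to\kappa_0$ and $n\to\infty$.

*Conclusion.* Given finitely many discs, choose the $z_j$ so that each disc contains one of them. For any $N$, consider the set of $\kappa\in(-1,1)$ for which some approximant of order $n\ge N$ has a pole in each disc. We have shown that this set has dense interior. Baire's theorem, applied to all $N$ and all finite families of discs with rational centres and radii, completes the proof. ∎

## 6. Example 2. A tame function attaining the logarithm: $h(z)(z^2-1)^{-1/2}$.

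**Theorem 4.** *There is a tame function $f$ such that*
$$\operatorname{ord}(f-p/q)\ge2\deg q+\log_8\deg q$$
*for rational functions $p/q$ with arbitrarily large $\deg q$.*

Indeed, the Chebyshev polynomials satisfy
$$\frac{U_{N-1}(z)}{T_N(z)}=\frac{1+O(z^{-2N})}{\sqrt{z^2-1}}.$$
For $N=8^L$, put
$$k_L(z)=\prod_{i=L+1}^{2L}\frac{z-x_i}{z-y_i},\qquad x_i=\cos\frac{(2^i+\frac12)\pi}{N},\quad y_i=\cos\frac{2^i\pi}{N}.$$
The $x_i$ are zeros of $T_N$ and the $y_i$ are zeros of $U_{N-1}$. So $k_LU_{N-1}/T_N$ has a denominator of degree $N-L$.

Below, an *annulus* means a set $r<|z-1|<2r$. Each annulus contains a bounded number of the $x_i$ and $y_i$, and all these points tend to $1$ as $L\to\infty$. Since $|x_i-y_i|=O(2^{-i}|1-y_i|)$, the mean of $\bigl|\log|k_L|\bigr|$ on any annulus is $O(2^{-L})$. Also $k_L\to1$ locally uniformly on $\overline{\mathbb C}\setminus\{1\}$.

We define rational functions $h_j=c_jk_{L_j}$ inductively, with $N_j=8^{L_j}$ and $N_0=1$. Take $\delta_j<2^{-j}$ smaller than the distance from $1$ to all earlier zeros and poles, and set
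$$c_j(z)=1+\sum_{i=1}^{2N_{j-1}}\frac{\epsilon_i}{z-1-4^{-i}\delta_j}.$$
The condition $h_j=1+O(z^{-2N_{j-1}-1})$ is a Vandermonde system for the $\epsilon_i$, whose solution tends to $0$ as $L_j\to\infty$. Choose $L_j>L_{j-1}$ so large that:

1. the zeros of $c_j$ are close to its poles, and the zeros and poles of $k_{L_j}$ are nearer to $1$ than these;
2. the mean of $\bigl|\log|h_j|\bigr|$ on every annulus is at most $2^{-j}$, and $|h_j-1|\le2^{-j}$ for $|z-1|\ge\delta_j$;
3. $L_j$ is at least twice the degree of the rational function $h_1\cdots h_{j-1}c_j$.

Then $h=\prod h_j$ is meromorphic in $\overline{\mathbb C}\setminus\{1\}$. It has a bounded number of zeros and poles in each annulus, and the means of $\bigl|\log|h|\bigr|$ on annuli are bounded. So $f=h/\sqrt{z^2-1}$ is tame, with $S=[-1,1]$ and $V=\{\pm1\}$.

The rational function $h_1\cdots h_jU_{N_j-1}/T_{N_j}$ has a denominator of degree $n_j\le N_j-L_j/2$. It matches $f$ to order at least
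$$2N_j\ge2n_j+L_j\ge2n_j+\log_8n_j.$$
These orders tend to infinity, so $n_j\to\infty$ by Theorem 1. ∎

This function is not Fuchsian. It shows that a bound for (2) smaller than logarithmic, valid for all Fuchsian functions, must use more than properties (a)–(c).

## References.

[AM] M. AIZENMAN, S. MOLCHANOV, Localization at large disorder and at extreme energies: an elementary derivation, *Comm. Math. Phys.* **157** (1993) 245–278.

[AY1] A.I. APTEKAREV, M.L. YATTSELEV, Padé approximants for functions with branch points: strong asymptotics of Nuttall–Stahl polynomials, *Acta Math.* **215** (2015) 217–280.

[AY2] A.I. APTEKAREV, M.L. YATTSELEV, Approximations of algebraic functions by rational ones: functional analogues of Diophantine approximants, Keldysh Institute preprint, 2016.

[BKT] L. BARATCHART, R. KÜSTNER, V. TOTIK, Zero distributions via orthogonality, *Ann. Inst. Fourier* **55** (2005) 1455–1499.

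[Chu] D.V. CHUDNOVSKY, G.V. CHUDNOVSKY, Rational approximations to solutions of linear differential equations, *Proc. Nat. Acad. Sci. USA* **80** (1983) 5158–5162.

[DZ] P. DEIFT, X. ZHOU, A steepest descent method for oscillatory Riemann–Hilbert problems. Asymptotics for the MKdV equation, *Ann. of Math.* **137** (1993) 295–368.

[Hö] L. HÖRMANDER, *The Analysis of Linear Partial Differential Operators I*, Springer, Berlin, 1983.

[Ko] E.R. KOLCHIN, Rational approximation to solutions of algebraic differential equations, *Proc. Amer. Math. Soc.* **10** (1959) 238–244.

[Lag] E. LAGUERRE, Sur la réduction en fractions continues d'une fraction qui satisfait à une équation différentielle linéaire du premier ordre dont les coefficients sont rationnels, *J. Math. Pures Appl. (4)* **1** (1885) 135–165.

[MRS] A. MARTÍNEZ-FINKELSHTEIN, E.A. RAKHMANOV, S.P. SUETIN, Heine, Hilbert, Padé, Riemann, and Stieltjes: John Nuttall's work 25 years later, *Contemp. Math.* **578** (2012) 165–193.

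[N] J. NUTTALL, Asymptotics of diagonal Hermite–Padé polynomials, *J. Approx. Theory* **42** (1984) 299–386.

[Os] C.F. OSGOOD, Sometimes effective Thue–Siegel–Roth–Schmidt–Nevanlinna bounds, or better, *J. Number Theory* **21** (1985) 347–389.

[Ri] R. RICHBERG, Stetige streng pseudokonvexe Funktionen, *Math. Ann.* **175** (1968) 257–286.

[St1] H. STAHL, The structure of extremal domains associated with an analytic function, *Complex Variables Theory Appl.* **4** (1985) 339–354.

[St2] H. STAHL, On the divergence of certain Padé approximant and the behaviour of the associated orthogonal polynomials, pp. 321–330 in *Lecture Notes Math.* **1171**, Springer, Berlin, 1985.

[St3] H. STAHL, The convergence of Padé approximants to functions with branch points, *J. Approx. Theory* **91** (1997) 139–204.

[St4] H. STAHL, Spurious poles in Padé approximation, *J. Comput. Appl. Math.* **99** (1998) 511–527.

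[St5] H. STAHL, Sets of minimal capacity and extremal domains, arXiv:1205.3811.

[U] S. UCHIYAMA, Rational approximations to algebraic functions, *J. Fac. Sci. Hokkaido Univ. Ser. I* **15** (1961) 173–192.

[Z] U. ZANNIER, Hyperelliptic continued fractions and generalized Jacobians, *Amer. J. Math.* **141** (2019) 1–40.
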